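\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\ff}{\mathbb F}
\newcommand{\pp}{\mathbb P}
\newcommand{\laz}{\mathbb L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\yy}{\mathfrak y}
\newcommand{\ii}{\mathfrak i}
\newcommand{\sz}{\operatorname{size}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Morava isotropy and generic splitting\\ of arbitrary Galois cohomology classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, outside a finite set of primes $p$ depending only on $n$, every class in $H^n(k,\mathbb Q_p/\mathbb Z_p(n-1))$ over a field of characteristic zero has a $p$-generic splitting variety. This extends Severi--Brauer varieties to all degrees, and the splitting property of Rost's norm varieties from symbols to all classes. The reason is a uniform bound on relations in Milnor K-theory mod $p$: over a $p$-special field, a relation of degree $n$ among $m$ elements follows from relations of degree two among polynomially many elements. The proof uses isotropy with respect to Morava K-theories.
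\end{abstract}

\section{Introduction}

Isotropic realisations measure a field extension $E/k$ by the varieties which become \emph{isotropic} over it, that is, acquire a closed point of degree prime to a given prime $p$. Vishik \cite{Vi} proved that extensions, taken up to the resulting $p$-equivalence, give pairwise different points $\mathfrak a_{p,E}$ of the Balmer spectrum of the Voevodsky category. One would like to know how much of the arithmetic of $E$ a single variety can express. The basic test is the vanishing of a Galois cohomology class $\alpha$.

A smooth projective variety $X/k$ is a \emph{$p$-generic splitting variety} for $\alpha$ if, for all extensions $E/k$,
$$
\alpha_E=0\quad\Longleftrightarrow\quad X_E\ \text{is isotropic}.
$$
For a Brauer class one takes the Severi--Brauer variety. Krashen \cite{Kr} constructed generic splitting varieties for more general classes of degree two. For a pure symbol mod $p$ one takes a norm variety of Rost \cite{Ro,SJ,KM}, the geometric input to the proof of the Bloch--Kato conjecture. For a general class of degree at least three, Demarche and Florence \cite{DF} found a \emph{countable} family of varieties which together detect the vanishing. They point out that norm varieties in these degrees were known only for pure symbols. We show that one variety is enough.

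\begin{theorem}\label{thm-split}
For each $n\geq 2$ there is a number $p_0(n)$ with the following property. If $p\geq p_0(n)$ is a prime and $k$ is a field of characteristic zero, then every class in $H^n(k,\mathbb Q_p/\mathbb Z_p(n-1))$ has a geometrically connected $p$-generic splitting variety.
\end{theorem}

The bound depends only on the degree. It does not depend on the field, on the order of the class, or on the number of symbols needed to write it.

The difficulty is one of finiteness. When a sum of symbols vanishes, it does so because of Steinberg relations among some auxiliary elements of the field, and nothing in the definition limits their number. Our main result supplies a limit, provided that we count relations in the Brauer group instead of single Steinberg relations. Recall that a field is \emph{$p$-special} if the degree of each of its finite extensions is a power of $p$.

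\begin{theorem}\label{thm-main}
For each $n\geq 2$ there are numbers $b=b(n)$ and $p_0(n)$ with the following property. Let $p\geq p_0(n)$ be a prime, and $F$ a $p$-special field of characteristic different from $p$. Let $V_0\subset F^*/p$ be a subspace of dimension at most $m$, where $m\geq2$. If $\omega\in\Lambda^nV_0$ vanishes in $K^M_n(F)/p$, then there is a subspace $W\subset F^*/p$ of dimension at most $m^b$ such that
$$
\omega\in\operatorname{Ker}\big(\Lambda^2W\to K_2^M(F)/p\big)\wedge\Lambda^{n-2}W .
$$
\end{theorem}

This also describes the varieties. If $\mu_p\subset k$ and $\alpha$ has order $p$, then $X$ can be chosen birational to a product of Severi--Brauer schemes over a split torus. If $\alpha$ is written in terms of $m$ elements of $k^*$, we can also arrange that $\dim X<p^{4m^b}$; see Theorem \ref{thm-modp}. For the Balmer spectrum, it follows that the isotropic points where $\alpha$ vanishes are exactly those in the support of one Chow motive; see Corollary \ref{cor-points}.

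The starting point is the notion of anisotropy for the Morava K-theories $K(t)$, introduced in \cite{Vi}. A $K(t)$-isotropic variety of dimension less than $p^t-1$ is isotropic. So, to find a point on a fixed variety, we may freely use $K(t)$-isotropic extensions with $t$ large. The new tool is Proposition \ref{prop-frame}. It trades a $K(t)$-isotropic extension for a Kummer extension in which about $p^t$ elements, chosen one after another, can be forced to be monomials in the radicals. For that many steps, the extension behaves like a totally ramified extension of a field of iterated Laurent series.

Varying a Kummer splitting field and counting with its Euler class is an idea from Rost's chain lemma \cite{Ro,SJ}. Our computation uses Quillen's power operations \cite{Qu} and their description by isogenies, due to Ando \cite{An}. The relation between Morava K-theories and Galois cohomology was explored by Sechin and Semenov \cite{SS}.

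The result has a definite limitation. The numbers $p_0(n)$ are effective but large, and we do not settle the question for the remaining primes, in particular for $p=2$. Remark \ref{rem-small} explains where the size of $p$ is used.

\section{Relations among symbols}\label{sect-rel}

Everywhere $p$ is an odd prime. Unless stated otherwise, fields have characteristic zero and contain $\mu_p$. Put $V(F)=F^*/p$, written additively, and $H^*(F)=K^M_*(F)/p$. The latter ring is a quotient of the exterior algebra $\Lambda V(F)$. By the norm residue theorem \cite{Vo2}, it is the Galois cohomology of $F$ mod $p$. For an extension $F'=F(\sqrt[p]{y})$ of degree $p$, the sequence
\begin{equation}\label{eq-exact}
H^j(F')\xrightarrow{\ N\ }H^j(F)\xrightarrow{\ y\cdot\ }H^{j+1}(F)\longrightarrow H^{j+1}(F')
\end{equation}
is exact. For $p$-special fields this is \cite[Proposition 5.2]{Vo1} combined with \cite{Vo2}. The general case follows by transfer.

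The \emph{length} of $\omega\in\Lambda^nV(F)$ is the least number of decomposable elements with sum $\omega$. Its \emph{rank} is the least dimension of a subspace $W$ with $\omega\in\Lambda^nW$. Length $\ell$ implies rank at most $n\ell$, and rank $m$ implies length at most $m^n$.

\begin{definition}
For a subspace $W\subset V(F)$, let $\cR(W)$ be the ideal of $\Lambda W$ generated by $\operatorname{Ker}(\Lambda^2W\to H^2(F))$. If $\omega$ vanishes in $H^n(F)$, let $\sz(\omega)$ be the least dimension of a subspace $W$ with $\omega\in\cR(W)$.
\end{definition}

Length, rank and size do not increase under field extensions. Theorem \ref{thm-main} bounds the size in terms of the rank. In degrees $n\leq2$ this bound is obvious.

Let $V_0\subset V(F)$ be finite-dimensional, and let $\omega\in\Lambda^nV_0$ with $n\geq2$. A \emph{pattern} for $\omega$ is a triple $S=(W,\phi,Q)$. Here $W$ is an abstract finite-dimensional $\ff_p$-space, $\phi:V_0\to W$ is a linear map, and $Q\subset\Lambda^2W$ is a subspace with $\phi(\omega)\in Q\wedge\Lambda^{n-2}W$. A \emph{solution} of $S$ over $E/F$ is a linear map $x:W\to V(E)$ such that $x\circ\phi$ is the restriction map and $x(Q)$ vanishes in $H^2(E)$.

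If there is a solution, then $\omega$ vanishes in $H^n(E)$ and $\sz(\omega_E)\leq\dim W$. Conversely, suppose that $\omega_E\in\cR(W)$ for a subspace $W\subset V(E)$ containing the image of $V_0$. Then $W$ is part of a pattern with a solution over $E$.

\begin{lemma}\label{lem-pattern}
Let $S$ be a pattern with $\dim W\leq c$, where $c\geq1$. There is a smooth $F$-variety $Z_S$ of dimension less than $p^{2c}-1$ which has an $E$-point exactly when $S$ has a solution over $E$. If $\phi$ is injective, $Z_S$ is a product of Severi--Brauer schemes over a split torus.
\end{lemma}

\begin{proof}
Choose $a_1,\dots,a_m\in F^*$ giving a basis of $V_0$, and choose a basis of $W$. Let $(\phi_{ij})$ be the matrix of $\phi$. The equations $a_i=u_i^p\prod_jx_j^{\phi_{ij}}$ in invertible variables $u_i,x_j$ define a finite \'etale cover $T$ of $\mathbb G_m^{\dim W}$. If $\phi$ is injective, we take a basis of $W$ beginning with the $\phi(a_i)$, and then $T$ is isomorphic to a split torus.

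Each element of a basis of $Q$ is a sum of at most $c/2$ decomposable elements. So it defines a tensor product of symbol algebras on $T$, of degree at most $p^{c/2}$. Let $Z_S$ be the fibre product over $T$ of their Severi--Brauer schemes. The claim about points follows from the Merkurjev--Suslin theorem. The dimension is at most $c+\binom c2p^{c/2}<p^{2c}-1$.
\end{proof}

\section{Morava K-theories and Kummer extensions}

\subsection{$K(t)$-isotropic extensions}

Let $\Omega^*$ be the algebraic cobordism of Levine and Morel \cite{LM}, with coefficient ring $\laz$. Let $v_t\in\laz$ be the coefficient of $x^{p^t}$ in the $p$-series of the universal formal group law, and put $I(t)=(p,v_1,\dots,v_{t-1})$.

For $t\geq1$, let $\Gamma_t$ be the Honda formal group law over $\ff_p$. It has $[p](x)=x^{p^t}$, and it agrees with $x+y$ in degrees below $p^t$. We use the ungraded Morava K-theory $K(t)=\Omega^*\otimes_\laz\ff_p$ defined by $\Gamma_t$, in which $v_t=1$.

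Following \cite{Vi}, call a smooth projective $X/F$ \emph{$K(t)$-isotropic} if the push-forward $K(t)(X)\to\ff_p$ is non-zero. Severi--Brauer varieties of dimension $p-1$ are $K(1)$-isotropic, because $[\pp^{p-1}]$ is non-zero in $K(1)$. The next lemma is standard; compare \cite[Section 4]{Vi}.

\begin{lemma}\label{lem-morava}
\begin{itemize}
\item[(1)] Let $f:X'\to X$ be a projective morphism of smooth connected varieties with $K(t)$-isotropic generic fibre. Then $f_*$ is surjective on $K(t)$.
\item[(2)] If $X$ is $K(t)$-isotropic, there is a morphism $Y\to X$ with $Y$ smooth projective, such that
$$
[Y]\equiv\lambda v_t^N\bmod I(t),\qquad \lambda\in\ff_p^*,\qquad \dim Y=N(p^t-1)\leq\dim X .
$$
In particular, $X$ is isotropic if $\dim X<p^t-1$.
\end{itemize}
\end{lemma}

\begin{proof}
By the generalised degree formula \cite[Theorem 4.4.7]{LM}, the $\laz$-module $\Omega^*(X)$ is generated by $1$ and by classes of positive codimension. The latter are nilpotent. In (1), the image of $f_*$ is an ideal containing an element which is non-zero at the generic point. This element is therefore a unit.

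In (2), choose $Y\to X$ of least dimension with $[Y]\notin I(t)$. The same formula gives $\dim Y\leq\dim X$. A Landweber--Novikov operation of positive degree sends $[Y]$ to a combination of classes of varieties of smaller dimension mapping to $X$. So $[Y]$ is primitive in $\laz/I(t)$. By \cite[Proposition 2.11]{La}, the primitive elements form the ring $\ff_p[v_t]$.
\end{proof}

By (1), $K(t)$-isotropy is a birational invariant. Call a finitely generated field extension $K(t)$-isotropic if its smooth projective models are. Again by (1), such extensions are closed under towers. They include the finite extensions of degree prime to $p$. A smooth projective variety with a point over a $K(t)$-isotropic extension is itself $K(t)$-isotropic.

\subsection{A test ring}

Fix integers $t,s\geq1$ and $h\geq t+s$, and put $q=p^h$. Given a formal group law and variables $z_1,\dots,z_s$ with $[p](z_i)=0$, write $\chi_\lambda$ for the formal sum of the $[\lambda_i](z_i)$, where $\lambda\in\ff_p^s$. Put
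$$
e=\prod_{\lambda\neq0}\chi_\lambda,\qquad \Phi(x)=\prod_\lambda(x-\chi_\lambda).
$$

Take the universal deformation of $\Gamma_h$ over the Lubin--Tate ring. Let $D$ be the algebra over this ring classifying $s$-tuples of $p$-torsion points $z_i$ for which $\Phi(x)$ divides $[p](x)$. By Drinfeld \cite[Proposition 4.3 and its proof]{Dr}, $D$ is a regular local ring, finite and flat over the Lubin--Tate ring. So $D$ is a domain of characteristic zero. The roots of $[p](x)$ in $D$ are simple, and hence $e\neq0$ in $D$.

We will compute in an explicit Artinian $D$-algebra. Consider
$$
\Delta(x)=\prod_{\lambda\in\ff_p^s}\Big(x-\sum_i\lambda_iz_i\Big)=x^{p^s}+\delta_{s-1}x^{p^{s-1}}+\dots+\delta_0x .
$$
The Dickson invariants $\delta_i$ are algebraically independent, and $\ff_p[z]$ is free over $\ff_p[\delta]$; see \cite{Wi}. Put $\nu=h-t-s$. Division of additive polynomials gives unique homogeneous $w_i,r_j\in\ff_p[\delta]$ with
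\begin{equation}\label{eq-div}
x^{p^{s+\nu}}=\sum_{i=0}^{\nu}w_i\,\Delta(x)^{p^i}+\sum_{j=0}^{s-1}r_j\,x^{p^j}.
\end{equation}
Write $w=w_0$. If $\nu=0$, then $w=1$. Define the graded ring
$$
A=\ff_p[z_1,\dots,z_s]/(r_0^{p^t},\dots,r_{s-1}^{p^t}),
$$
and equip it with the law $\Gamma_h$.

\begin{lemma}\label{lem-test}
\begin{itemize}
\item[(1)] In $A$ we have $z_i^q=0$, and in $A[x]$ we have
$$
x^q\equiv w^{p^t}\Phi(x)^{p^t}\bmod\Phi(x)^{p^t+1}.
$$
In particular, the $z_i$ define a homomorphism $D\to A$.
\item[(2)] Suppose that $N\leq s$ or $h=t+s$. Then $w^{Np^t}e^{p^t-1}\neq0$ in $A$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Raising (\ref{eq-div}) to the power $p^t$, we get $x^q=\sum_i w_i^{p^t}\Delta(x)^{p^{t+i}}$ in $A[x]$. Since $\Delta(z_i)=0$, we have $z_i^q=0$. As $t\geq1$, the elements $z_i^{p^t}$ have zero $(q/p)$-th power. On such elements $\Gamma_h$ is ordinary addition, because a monomial of degree at least $q$ in two variables has an exponent at least $q/p$. The coefficients of $\Gamma_h$ lie in $\ff_p$, so $\chi_\lambda^{p^t}=\sum_i\lambda_iz_i^{p^t}$. Thus $\Phi^{p^t}=\Delta^{p^t}$, and (1) follows.

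(2) We first show, by induction on $s\geq 0$ with $\nu$ fixed, that
$$
w^s\notin(r_0,\dots,r_{s-1})\subset\ff_p[\delta].
$$
This is clear for $s=0$. Let $s\geq1$. At a common zero of the $r_j$ over a field, $\Delta$ divides a power of $x$, so all $\delta_i$ vanish. Hence the $r_j$ form a regular sequence in any order. Comparing the coefficients of $x$ in (\ref{eq-div}) gives $r_0=-w\delta_0$. So $w$ is not a zero-divisor modulo $(r_1,\dots,r_{s-1})$.

If $w^s$ belonged to $(r_0,\dots,r_{s-1})$, we would therefore have $w^{s-1}\in(\delta_0,r_1,\dots,r_{s-1})$. But modulo $\delta_0$, equation (\ref{eq-div}) is the same equation for $s-1$, in the variable $x^p$. This contradicts the inductive hypothesis.

So $w^N\notin(r_0,\dots,r_{s-1})$ under either of our assumptions. The ring $\ff_p[\delta]$ is free over its subring of $p^t$-th powers, with a basis containing $\delta_0^{p^t-1}$. Also, $\ff_p[z]$ is free over $\ff_p[\delta]$. Hence $w^{Np^t}\delta_0^{p^t-1}\neq0$ in $A$. Up to sign, this is the lowest homogeneous component of $w^{Np^t}e^{p^t-1}$.
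\end{proof}

\subsection{Frames}

Keep $t,s,h$ as above, and fix a field $F$. Let $G=\mu_p^s$ act on $U=(\mathbb A^q\setminus0)^s$ by scalars on each factor, and put $B=U/G$. Each factor of $B$ is the complement of the zero section in the line bundle $\cO(-p)$ on $\pp^{q-1}$. The first Chern class of this bundle vanishes in $K(h)$. Therefore
$$
R:=K(h)(B)=\ff_p[z_1,\dots,z_s]/(z_1^q,\dots,z_s^q),
$$
where the $z_i$ are the hyperplane classes. The ring $A$ is a quotient of $R$. The direct image of $\cO_U$ on $B$ is a sum of line bundles $\cL_\lambda$, $\lambda\in\ff_p^s$, with $c_1(\cL_\lambda)=\chi_\lambda$.

\begin{definition}
A \emph{frame} is a finitely generated extension $E/F$ together with a point of $B(E)$. A \emph{model} of it is a smooth variety $X$ with function field $E$, with a projective morphism $X\to B$ extending this point. Let $\ii(E)$ be the ideal of $A$ which is the image of
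$$
K(h)(X)\longrightarrow R\longrightarrow A .
$$
The \emph{reserve} of $E$ is the largest $r\geq0$ with $e^r\,\ii(E)\neq0$. It is $-1$ if $\ii(E)=0$.
\end{definition}

By Lemma \ref{lem-morava}(1), $\ii(E)$ does not depend on the model. Any finitely generated extension of a frame is a frame, and a $K(h)$-isotropic extension has the same ideal.

Pulling back $U\to B$, we get elements $y_1,\dots,y_s\in E^*$ and the algebra
$$
L=E[\eta_1,\dots,\eta_s]/(\eta_1^p-y_1,\dots,\eta_s^p-y_s).
$$
For $J\subset\{1,\dots,s\}$, let $L_J$ be the subalgebra generated by the $\eta_i$ with $i\in J$.

\begin{lemma}\label{lem-reserve}
If the reserve of $E$ is positive, then $L$ is a field and $E/F$ is $K(h)$-isotropic.
\end{lemma}

\begin{proof}
If $L$ is not a field, some non-trivial character $\lambda$ gives a $\mu_p$-torsor which is trivial over $E$, and so over a model $X$. Then $\chi_\lambda$ vanishes on $X$, and $e\,\ii(E)=0$.

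The image of $K(h)(X)$ in $R$ is a non-zero ideal, so it contains the socle element $\prod_i z_i^{q-1}$. Compactify $B$ to $\bar B=\pp(\cO\oplus\cO(-p))^s$. Extend $X\to B$ to a morphism $f:\bar X\to\bar B$ with $\bar X$ smooth projective. By localisation, there is $x\in K(h)(\bar X)$ such that $f_*x-\prod_i z_i^{q-1}$ comes from the boundary of $\bar B$.

Let $\xi_i$ be the class of the zero section in the $i$-th factor. It restricts to zero on both boundary sections of that factor, since they are disjoint and $c_1(\cO(-p))=0$. So $\prod_i\xi_i$ kills all classes coming from the boundary. Hence $f_*x\cdot\prod_i\xi_i=\prod_i\xi_iz_i^{q-1}$, which is the class of a rational point. Thus $\bar X$ is $K(h)$-isotropic.
\end{proof}

We say that a property can be \emph{arranged at cost $r$} if, whenever the reserve of $E$ is greater than $r$, the property holds over some finitely generated extension whose reserve is smaller by at most $r$. We then call the new frame $E$ again. The reserve stays positive, so $L$ remains a field.

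\begin{lemma}\label{lem-weil}
Let $L'/L_J$ be a $K(h)$-isotropic extension. At cost $0$ we can arrange that $L'$ embeds over the old field $L_J$ into the new one.
\end{lemma}

\begin{proof}
Let $X$ be a smooth projective model of $L'/L_J$. Choose $Y\to X$ with $[Y]\neq0$ in $K(h)$. Classes in $\laz$ do not change under field extensions, so the Weil restriction $R_{L_J/E}Y$ has class $[Y]^{[L_J:E]}$. Hence some component of $R_{L_J/E}X$ is $K(h)$-isotropic. Replace $E$ by its function field. The canonical morphism $(R_{L_J/E}X)_{L_J}\to X$ is smooth, so it takes generic points to the generic point. This gives the embedding.
\end{proof}

The next lemma is the reason for measuring the reserve by powers of $e$.

\begin{lemma}\label{lem-monomial}
Let $g\in L_J^*$. At cost $1$, and by a finite extension, we can arrange that
$$
g\in E^*\cdot\eta^\lambda\cdot(L_J^*)^p\quad\text{for some }\lambda\in\ff_p^J .
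$$
\end{lemma}

\begin{proof}
Let $X$ be a model of $E$, and let $\cL_J=\bigoplus_{\lambda\in\ff_p^J}\cL_\lambda$. This is an \'etale algebra on $X$ with generic fibre $L_J$. After blowing up $X$, we may assume that the line $Eg$ extends to a line subbundle $\mathcal M\subset\cL_J$. Put $z=c_1(\mathcal M)$.

Let $X_\lambda$ be the zero locus of $\mathcal M\to\bigoplus_{\mu\neq\lambda}\cL_\mu$, where $\mu$ runs over $\ff_p^J$. The class
$$
\varepsilon_\lambda=\prod_{\mu\neq\lambda}(z-\chi_\mu)
$$
is a multiple of the top Chern class of $\mathcal M^{-1}\otimes\bigoplus_{\mu\neq\lambda}\cL_\mu$. So it vanishes outside $X_\lambda$.

In $D$, the difference $\chi_\lambda-\chi_\mu$ is a unit multiple of $\chi_{\lambda-\mu}$. Thus $a_\lambda=e/\prod_{\mu\neq\lambda}(\chi_\lambda-\chi_\mu)$ belongs to $D$. Lagrange interpolation gives the identity $e=\sum_\lambda a_\lambda\varepsilon_\lambda$ in the polynomial ring $D[z]$. It therefore holds in $K(h)(X)\otimes_RA$. Consequently, $e\,\ii(E)$ lies in the ideal generated by push-forwards of classes from the $X_\lambda$.

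Consider the torus $T=\cL_J^*/\mathbb G_m$ over $X$. It is open in $\pp(\cL_J)$, and each $\cL_\lambda$ is a section of it. The subbundle $\mathcal M$ is a section of $T$ over a dense open $X^\circ$ which contains all the $X_\lambda$. Let $S_\lambda\to X^\circ$ be the finite \'etale cover parametrising $p$-th roots of $\mathcal M\cL_\lambda^{-1}$ in $T$. By Hilbert's Theorem 90, the required property holds over the function field $E'$ of any component of any $S_\lambda$.

Over $X_\lambda$, the cover $S_\lambda$ has the unit section. So $X_\lambda$ embeds into $S_\lambda$. Being proper over $B$, it remains closed in a smooth compactification of $S_\lambda$ over $B$. Therefore $e\,\ii(E)\subset\sum_{E'}\ii(E')$, and one of the fields $E'$ has the required reserve.
\end{proof}

It remains to produce frames with a large reserve.

\begin{proposition}\label{prop-frame}
Let $F'/F$ be $K(t)$-isotropic, with $\trdeg(F'/F)\leq N(p^t-1)$ and $N<p^t-1$. Suppose that $N\leq s$ or $h=t+s$. Then there is a frame $E$ of reserve at least $p^t-1-N$ such that $F'$ embeds into $L$ over $F$, and
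$$
\trdeg(E/F)=p^s\trdeg(F'/F)+sp^h .
$$
\end{proposition}

\begin{proof}
Let $X$ be a smooth projective model of $F'$. Choose $Y\to X$ as in Lemma \ref{lem-morava}(2). Decreasing $N$, we may assume that $[Y]\equiv\lambda v_t^N$ modulo $I(t)$. Write $X^{\times G}$ for the product of $p^s$ copies of $X$, permuted by $G$.

The variety $(X^{\times G}\times U)/G$ is smooth and projective over $B$. The function fields $E$ of its components are frames of the stated transcendence degree. The projection of $X^{\times G}\times U$ to a factor $X$ is smooth, so it embeds $F'$ into each of the algebras $L$. The sum of the ideals $\ii(E)$ contains the image in $A$ of
$$
P(Y)=\big[(Y^{\times G}\times U)/G\to B\big].
$$
By Lemma \ref{lem-test}(2), it is enough to show that this image is a unit multiple of $(e\,w^{p^t})^N$.

The class $P(Y)$ comes from the analogous class in
$$
\Omega^*(BG)=\laz[[z_1,\dots,z_s]]/([p](z_1),\dots,[p](z_s))=MU^*(BG).
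$$
The map from this ring to $A$ factors through $D$. To compute the class, we may descend $Y$ to a finitely generated field and take complex points. The fixed locus of $G$ on $Y^{\times G}$ is the diagonal. Its normal bundle is the tensor product of $T_Y$ with the sum of all non-trivial characters. Put
$$
\gamma(x)=\prod_{\mu\in\ff_p^s}(x+_{\Gamma}\chi_\mu)=ex+\dots\in D[[x]],
$$
where $\Gamma$ is the formal group law over $D$. The fixed point formula \cite{tD,Qu} says that, in $D[e^{-1}]$,
$$
P(Y)=\int_Y\prod_j\frac{\tau_j}{\gamma(\tau_j)},
$$
where the $\tau_j$ are the Chern roots of $T_Y$.

By the Riemann--Roch formula for a change of orientation (see \cite[Section 3.1]{Vi}), the right side equals $\varphi([Y])$. Here $\varphi:\laz\to D[e^{-1}]$ classifies the law $\Gamma'$ defined by $\gamma(x+_\Gamma x')=\gamma(x)+_{\Gamma'}\gamma(x')$. This applies to every smooth projective $Y$. As $D$ is a domain, $\varphi$ takes values in $D$. So the identity $[p]_{\Gamma'}(\gamma(x))=\gamma([p]_\Gamma(x))$ holds over $D$, and we can map it to $A$.

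Write $[p]_{\Gamma'}(x)=\sum_i c_ix^i$ over $A$. By Lemma \ref{lem-test}(1),
$$
\sum_ic_i\,\gamma(x)^i=\gamma(x^q)\equiv e\,w^{p^t}\Phi(x)^{p^t}\bmod\Phi(x)^{p^t+1}.
$$
In $A[[x]]$, the series $\gamma$ is a unit multiple of $\Phi$. The polynomial $\Phi$ vanishes at $0$, and it is not a zero-divisor because it divides $x^q$. Dividing successively by $\Phi$ and setting $x=0$, we find that $c_i=0$ for $i<p^t$, and that $c_{p^t}$ is a unit multiple of $e\,w^{p^t}$. Thus $\varphi$ sends $I(t)$ to zero in $A$, and sends $v_t$ to a unit multiple of $e\,w^{p^t}$.
\end{proof}

\section{The Main Theorem}

\subsection{The strategy of the proof}

Proposition \ref{prop-frame} is used in two ways. With $h=t+s$ it raises the height of an extension from $t$ to $t+s$. With $s\geq N$ it allows any height, and a sufficiently large height gives honest isotropy.

The first step is to bring relations down from $L$ to $E$. If an element has small size over $L$, we make all the elements involved monomials. We obtain a relation of small size over $E$, valid modulo $y_1,\dots,y_s$. This is Lemma \ref{lem-descent}.

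The second step shortens an arbitrary element to length $t^{n-1}$ over a $K(t)$-isotropic extension, with polynomial control of all the data. For $t=1$ we split the symbols by Severi--Brauer varieties, and then we raise the height repeatedly. This is Proposition \ref{prop-short}.

The third step shows that a relation which has small size over such an extension already has small size over the ground field. After the first step it takes the form $\sum_i y_i\beta_i=0$. Over a field of Laurent series in the $y_i$, one would now take residues. We imitate this using (\ref{eq-exact}) and the reserve, and then use induction on the degree. This is Proposition \ref{prop-key}.

Finally, the second step with $t$ about $\log m$ reduces a relation of rank $m$ to one of much smaller rank. So we can argue by induction on $m$. All the costs are polynomial in $m$, and the reserve is about $p^t$.

\subsection{The proof}

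Let $E$ be a frame. If a subspace $W\subset V(E)$ contains $y_1,\dots,y_s$, we denote by $\yy$ the ideal they generate in $\Lambda W$.

\begin{lemma}\label{lem-norm}
Let $i\notin J$, and let $\xi\in\Lambda^jV(L_{J\cup\{i\}})$ have rank at most $r$. At cost $r$, and by a finite extension, we can arrange that the norm of $\xi$ in $H^j(L_J)$ is divisible by $y_i$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem-monomial} to $r$ elements in terms of which $\xi$ is written. Then $\xi=\xi_0+\eta_i\xi_1$, where $\xi_0$ and $\xi_1$ are defined over $L_J$. By the projection formula, the norm is $y_i\xi_1$.
\end{proof}

\begin{lemma}\label{lem-descent}
Let $\widetilde W\subset V(L)$ be a subspace of dimension at most $c$, where $c\geq1$. Suppose that it contains the image of a subspace $W_0\subset V(E)$. At cost $sc^2$, and by a finite extension, we can arrange the following. There are a subspace $W\subset V(E)$ of dimension at most $2sc^2$, containing $W_0$ and all $y_i$, and a linear map $\pi:\widetilde W\to W$, such that
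\begin{itemize}
\item[(1)] $\pi(\beta_L)\equiv\beta\bmod\yy$ for all $\beta\in\Lambda W_0$;
\item[(2)] $\pi(\cR(\widetilde W))\subset\cR(W)+\yy$.
\end{itemize}
Here $\widetilde W$ and $\cR(\widetilde W)$ are taken over the original field $L$.
\end{lemma}

\begin{proof}
Put $L_i=L_{\{1,\dots,i\}}$. Let $M_i$ be the formal direct sum $V(E)\oplus\ff_p\eta_1\oplus\dots\oplus\ff_p\eta_i$, with its natural map to $V(L_i)$. Let $\rho:M_s\to V(E)$ be the projection.

Choose a basis of $\widetilde W$ extending a basis of the image of $W_0$. Lift the vectors of the latter basis to $W_0$. By Lemma \ref{lem-monomial}, at cost $c$ we can lift the remaining vectors to $M_s$. Let $\pi$ be the resulting map $\widetilde W\to M_s$ followed by $\rho$. The kernel of $V(E)\to V(L)$ is spanned by the $y_i$, so (1) holds.

Let $\theta$ be an element of a basis of $\operatorname{Ker}(\Lambda^2\widetilde W\to H^2(L))$, and let $\theta_s\in\Lambda^2M_s$ be its lift. By descending induction on $i$, we construct $\theta_i\in\Lambda^2M_i$ vanishing in $H^2(L_i)$. Write
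$$
\theta_i=\theta'+\eta_i\wedge x,\qquad\theta'\in\Lambda^2M_{i-1},\quad x\in M_{i-1}.
$$
Taking the norm gives $y_ix=0$ in $H^2(L_{i-1})$. So $x$ is a norm from $L_i$, by (\ref{eq-exact}). By Lemma \ref{lem-norm}, at cost $1$ we can arrange that $x$ vanishes in $V(L_i)$. Then $\theta'$ vanishes in $H^2(L_i)$. By (\ref{eq-exact}), $\theta'=y_i\kappa_i$ in $H^2(L_{i-1})$ for some $\kappa_i\in V(L_{i-1})$. At cost $1$ we can lift $\kappa_i$ to $M_{i-1}$. Put $\theta_{i-1}=\theta'-y_i\wedge\kappa_i$.

At the end we obtain
$$
\theta_0=\pi(\theta)-\sum_iy_i\wedge\rho(\kappa_i),
$$
which vanishes in $H^2(E)$. Do this for each $\theta$ in the basis. Let $W$ be spanned by $\pi(\widetilde W)$, the $y_i$ and all the $\rho(\kappa_i)$. Then (2) holds. The cost is at most $c+2s\binom c2\leq sc^2$, and $\dim W\leq c+s+s\binom c2\leq2sc^2$.
\end{proof}

Denote by $\mathrm S_n(t,f)$ the following statement.
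\begin{quote}
For every field $F$ and every $\omega\in\Lambda^nV(F)$ of length at most $\ell$, there are a $K(t)$-isotropic extension $F'/F$, a subspace $W\subset V(F')$, and $\omega'\in\Lambda^nW$ of length at most $t^{n-1}$, such that
$$
\omega_{F'}-\omega'\in\cR(W),\qquad\dim W\leq\ell f,\qquad\trdeg(F'/F)\leq\ell f\,(p^t-1).
$$
\end{quote}
For $n\geq2$, the statement $\mathrm S_n(1,n)$ holds with $\omega'=0$. Indeed, let $W$ be spanned by the factors of the $\ell$ summands. Let $F'$ be the function field of the product of $\ell$ Severi--Brauer varieties, one for the first two factors of each summand.

\begin{proposition}\label{prop-short}
For each $n\geq1$ there is $a=a(n)$ such that $\mathrm S_n(t,(t+1)^a)$ holds for all $t\geq1$, provided that $p$ exceeds a bound depending only on $n$.
\end{proposition}

\begin{proof}
We use induction on $n$. For $n=1$ take $F'=F$ and $\omega'=\omega$. Let $n\geq2$. We claim that there is an integer $d\geq1$, depending only on $n$, such that for $1\leq u<t$ and integers $f\geq1$,
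\begin{equation}\label{eq-raise}
\mathrm S_n(u,f)\ \text{ and }\ ((t+1)f)^d<p^u\quad\Longrightarrow\quad\mathrm S_n\big(t,((t+1)f)^d\big).
\end{equation}

First let $\omega$ have length at most $\ell_0=t^{n-1}+1$. Apply $\mathrm S_n(u,f)$ to get $F'$, $W'$ and $\omega'$. Apply Proposition \ref{prop-frame} with $u$ in place of $t$, and with $s=t-u$, $h=t$, $N=\ell_0f$. We get a frame $E$ of reserve at least $p^u-1-N$, with $F'\subset L$ and
$$
\trdeg(E/F)\leq(N+2s)(p^t-1).
$$
Let $W_0$ be spanned by the factors of $\omega$. Let $\widetilde W\subset V(L)$ be spanned by the images of $W_0$ and $W'$. Its dimension is at most $c=\ell_0(f+n)$. If $d$ is large enough, the hypothesis of (\ref{eq-raise}) gives $p^u-1-N>sc^2$. Lemma \ref{lem-descent} then provides $W_1$ of dimension at most $2sc^2$, and $\beta_i\in\Lambda^{n-1}W_1$, with
$$
\omega-\pi(\omega')-\sum_{i=1}^sy_i\wedge\beta_i\in\cR(W_1).
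$$
The extension $E/F$ is $K(t)$-isotropic by Lemma \ref{lem-reserve}.

Each $\beta_i$ has length at most $(2sc^2)^{n-1}$. Apply the proposition in degree $n-1$, at height $t$, to the $\beta_i$ in turn. Add the resulting subspaces to $W_1$, and call the sum $W$. Modulo $\cR(W)$, the element $\omega$ now has length at most
$$
u^{n-1}+(t-u)t^{n-2}\leq t^{n-1}.
$$
Both $\dim W$ and the total transcendence degree divided by $p^t-1$ are bounded by a polynomial in $t$ and $f$ which depends only on $n$.

If $\omega$ has length $\ell>t^{n-1}$, apply this to $\ell_0$ of its summands. The length drops, so at most $\ell$ repetitions are needed. Adding up the subspaces, together with the span of the original factors, proves (\ref{eq-raise}).

Choose an integer $a\geq2d$ with $2^a\geq(2n)^d$, and let $p\geq3^{2da}$. We prove $\mathrm S_n(t,(t+1)^a)$ by induction on $t$. It holds for $t=1$. Let $t\geq2$. If $t+1<2^{2d}$, take $u=1$ and $f=n$. Otherwise take the largest $u$ with $(u+1)^{2d}\leq t+1$, and $f=(u+1)^a$. In both cases $\mathrm S_n(u,f)$ holds, and
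$$
((t+1)f)^d\leq(t+1)^a<(u+2)^{2da}\leq3^{2dau}\leq p^u .
$$
So (\ref{eq-raise}) applies.
\end{proof}

Over a field which is not $p$-special, Theorem \ref{thm-main} gives its bound over some finite extension of degree prime to $p$. To see this, pass to a $p$-special closure and note that only finitely many elements and relations are involved. We use this form in the induction.

\begin{proposition}\label{prop-key}
Let $n\geq3$, and assume Theorem \ref{thm-main} in degrees less than $n$. There is $d=d(n)\geq1$ such that the following holds when $p$ exceeds a bound depending only on $n$.

Let $F$ be $p$-special. Let $t\geq1$ and $c\geq\max(t,2)$ be integers with $c^d<p^t$. Let $\omega\in\Lambda^nV(F)$ have rank at most $c$ and vanish in $H^n(F)$. Suppose that $\sz(\omega_{F'})\leq c$ for some $K(t)$-isotropic $F'/F$ of transcendence degree at most $c(p^t-1)$. Then $\sz(\omega)\leq c^d$.
\end{proposition}

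\begin{proof}
Let $b'\geq1$ be an integer exponent for Theorem \ref{thm-main} which works in all degrees less than $n$. Put $s=c$, and define
$$
c_1=2s(2c)^2,\qquad c_{j+1}=2s\big(c_j+s^nc_j^{b'}\big)^2,\qquad h=2c_{n+1}.
$$
These are polynomials in $c$ depending only on $n$, and $h\geq t+s$. By Proposition \ref{prop-frame}, there is a frame $E$ of reserve at least $p^t-1-c$ with $F'\subset L$.

Let $\omega\in\Lambda^nV_0$ with $\dim V_0\leq c$. Extending $E$, we will construct subspaces $W_j\subset V(E)$ for $1\leq j\leq n+1$. They will contain all $y_i$ and the image of $V_0$, and will satisfy
\begin{equation}\label{eq-layer}
\dim W_j\leq c_j,\qquad\omega\in\cR(W_j)+\yy^j .
\end{equation}
We have $\omega_L\in\cR(\widetilde W)$ for some $\widetilde W$ of dimension at most $2c$ containing the image of $V_0$. So Lemma \ref{lem-descent} gives $W_1$ at cost at most $c_1$.

Suppose that we have $W_j$, where $j\leq n$. Write
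$$
\omega\equiv\sum_{|I|=j}y_I\wedge\beta_I\bmod\cR(W_j),\qquad\beta_I\in\Lambda^{n-j}W_j .
$$
Here $I$ runs over subsets of $\{1,\dots,s\}$, and $y_I$ is the product of the $y_i$ with $i\in I$. Fix $I$. Since $\omega$ vanishes in $H^n(F)$, we have $y_I\beta_I=0$ in $H^n(L_J)$, where $J$ is the complement of $I$.

We remove the factors of $y_I$ one at a time. Suppose that $y_{I'}\beta_I=0$ in $H^*(L_{J'})$, where $I'\subset I$ has complement $J'$. Take $i\in I'$ and put $I''=I'\setminus\{i\}$. By (\ref{eq-exact}), $y_{I''}\beta_I$ is the norm of a class $\xi$ of degree less than $n$ over $L_{J'\cup\{i\}}$.

We know nothing about the rank of $\xi$. However, by Proposition \ref{prop-short} at height $h$ and Lemma \ref{lem-weil}, at cost $0$ we can arrange that $\xi$ has a representative of rank at most $nh^n$. By Lemma \ref{lem-norm}, at cost $nh^n$ we then get $y_{I''}\beta_I=0$ over $L_{J'\cup\{i\}}$. The elements used to write $\xi$ are \emph{not} added to $W_j$. This is why the numbers $c_j$ could be chosen before $h$.

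Repeating this for all $I$, at cost at most $n^2s^nh^n$ we arrange that every $\beta_I$ vanishes in $H^{n-j}(L)$. Now apply Theorem \ref{thm-main} in degree $n-j$ (there is nothing to prove if $n-j\leq1$), together with Lemma \ref{lem-weil}. At cost $0$, each $(\beta_I)_L$ has size at most $c_j^{b'}$. So all of them lie in $\cR(\widetilde W)$ for one subspace $\widetilde W$ of dimension at most $c_j+s^nc_j^{b'}$ containing the image of $W_j$.

At cost at most $c_{j+1}$, Lemma \ref{lem-descent} gives $W_{j+1}\supset W_j$ with $\beta_I\in\cR(W_{j+1})+\yy$ for all $I$. This proves (\ref{eq-layer}) for $j+1$.

The total cost is bounded by a polynomial in $c$ depending only on $n$. Choose $d$ such that, for all $c\geq2$, the number $c^d$ exceeds both $c_{n+1}$ and the total cost plus $c+1$. Then all the steps are allowed, and the final frame has positive reserve. By Lemma \ref{lem-reserve}, $E/F$ is $K(h)$-isotropic.

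The ideal $\yy^{n+1}$ is zero in degree $n$, so $\omega_E\in\cR(W_{n+1})$. Thus some pattern $S$ for $\omega$, on a space of dimension at most $c_{n+1}$, has a solution over $E$. Let $Z$ be a component of $Z_S$ with an $E$-point. A smooth projective compactification of $Z$ is $K(h)$-isotropic. Its dimension is less than $p^h-1$ by Lemma \ref{lem-pattern}, so it is isotropic by Lemma \ref{lem-morava}(2).

By the moving lemma, $Z$ itself has a closed point of degree prime to $p$. As $F$ is $p$-special, this point is rational. Hence $\sz(\omega)\leq c_{n+1}\leq c^d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
First let $F$ have characteristic zero. Being $p$-special, it contains $\mu_p$. We use induction on $n$, the case $n=2$ being obvious. Let $n\geq3$, and let $a$ and $d$ be given by Propositions \ref{prop-short} and \ref{prop-key}. Choose $m_0\geq2$ such that, for $m>m_0$ and $t=\lceil\log_2m\rceil$,
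$$
(t+1)^a\leq m\qquad\text{and}\qquad(nt^{n-1})^{2d}\leq m .
$$
Put $b=2d(n+1)$. Choose $p_0(n)$ greater than $m_0^b$ and than the bounds required in the two propositions. Let $p\geq p_0(n)$. We show by induction on $m\geq2$ that a relation $\omega$ of rank at most $m$ has size at most $m^b$.

If $m\leq m_0$, use $\mathrm S_n(1,n)$ with $\omega'=0$. Proposition \ref{prop-key} applies with $t=1$ and $c=nm^n$, since $c^d\leq m^b<p$.

Let $m>m_0$ and $t=\lceil\log_2m\rceil$. Proposition \ref{prop-short} gives $F'$, $W$ and $\omega'$, with $\dim W\leq m^{n+1}$ and $\trdeg(F'/F)\leq m^{n+1}(p^t-1)$. The element $\omega'$ vanishes in $H^n(F')$ and has rank at most $nt^{n-1}\leq m^{1/(2d)}<m$. By induction, its size is at most $m^{b/(2d)}=m^{n+1}$ after an extension of $F'$ of degree prime to $p$. Over this field, $\omega$ has size at most $c=2m^{n+1}$. Since
$$
c^d\leq m^b\leq2^{bt}<p^t,
$$
Proposition \ref{prop-key} gives $\sz(\omega)\leq m^b$.

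Now let $F$ have positive characteristic different from $p$. It is perfect. Let $\widehat F$ be the fraction field of its ring of Witt vectors. The Teichm\"uller lift of $\omega$ vanishes in $K_n^M(\widehat F)/p$, because principal units are $p$-th powers. So it has size at most $m^b$ over a finite extension $\widehat F'$ of degree prime to $p$. The residue field of $\widehat F'$ is again $F$. It remains to apply the specialisation homomorphism of rings $K_*^M(\widehat F')/p\to K^M_*(F)/p$.
\end{proof}

\begin{remark}\label{rem-small}
Both inductions start at height $1$, where the reserve is smaller than $p$. The cost of the first step is a constant depending on $n$, and $p$ has to exceed it. So the argument as given does not start for small primes.
\end{remark}

\section{Applications}

\subsection{Generic splitting varieties}

In this section $n\geq2$ and $p\geq p_0(n)$. We use two standard consequences of specialisation. Let $Z$ be a smooth connected variety over $E$ with a rational point. Then Galois cohomology of $E$ injects into that of $E(Z)$. Also, a projective $E$-variety which is isotropic over $E(Z)$ is isotropic over $E$. By transfer, it is enough to test the $p$-generic splitting property on $p$-special fields.

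\begin{theorem}\label{thm-modp}
Let $k$ have characteristic zero and contain $\mu_p$. Let $\alpha\in K_n^M(k)/p$ have a representative of rank at most $m$, where $m\geq2$. Then $\alpha$ has a $p$-generic splitting variety of dimension less than $p^{4m^b}$ which is birational to a product of Severi--Brauer schemes over a split torus.
\end{theorem}

\begin{proof}
Let $\omega\in\Lambda^nV_0$ represent $\alpha$, with $\dim V_0\leq m$. Up to isomorphism, there are finitely many patterns $S_i=(W_i,\phi_i,Q_i)$ for $\omega$ with $\dim W_i\leq m+m^b$. By Theorem \ref{thm-main}, one of them has a solution over any given $p$-special splitting field.

We combine them into one pattern $S=(W,\phi,Q)$ by setting
$$
W=\bigoplus_iW_i,\qquad\phi=\sum_i\phi_i,\qquad Q=\sum_iQ_i+\sum_{i<j}W_i\wedge W_j .
$$
This is a pattern, because $\phi(\omega)\equiv\sum_i\phi_i(\omega)$ modulo the mixed products. A solution of $S_i$ extends by zero to a solution of $S$. The map $\phi$ is injective, since $(V_0,\mathrm{id},\Lambda^2V_0)$ is among the $S_i$. So $Z=Z_S$ is geometrically connected. Its function field splits $\alpha$, and it has a point over every $p$-special splitting field.

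Let $E_0$ be a $p$-special closure of $k(Z)$. Some $S_i$ has a solution over $E_0$. The map $V(k)\to V(E_0)$ is injective, so $\phi_i$ is injective. Let $X$ be a smooth projective compactification of $Z_{S_i}$. By Lemma \ref{lem-pattern}, it has the stated form and dimension.

Let $E/k$ be $p$-special. If $X$ has an $E$-point, then $\alpha_E=0$, because $k(X)$ splits $\alpha$. Conversely, let $\alpha_E=0$. Then $Z$ has an $E$-point. The variety $X$ is isotropic over $k(Z)$, hence over $E(Z)$, and so over $E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-split}]
Here $k$ need not contain $\mu_p$. By the norm residue theorem, over every extension of $k$ the $p$-torsion of $H^n(-,\mathbb Q_p/\mathbb Z_p(n-1))$ is $H^n(-,\mu_p^{\otimes(n-1)})$.

Suppose first that $p\alpha=0$. Let $k'=k(\mu_p)$, and let $X'$ be the variety given by Theorem \ref{thm-modp} for $\alpha_{k'}$. For a $p$-special $E/k$, the algebra $E\otimes_kk'$ is a product of copies of $E$. So $R_{k'/k}X'$ has an $E$-point if and only if $\alpha_E=0$.

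In general we use induction on the order of $\alpha$. Let $X_1$ be a geometrically connected $p$-generic splitting variety for $p\alpha$. Over $k(X_1)$ the class $\alpha$ is killed by $p$, so it has such a variety $X_2$. Let $X$ be a smooth projective $k$-model of $k(X_1)(X_2)$. It is geometrically connected, and $k(X)$ splits $\alpha$. So $\alpha$ vanishes wherever $X$ is isotropic.

Conversely, let $E$ be $p$-special with $\alpha_E=0$. Then $X_1$ has an $E$-point, and $X_2$ is isotropic over $E(X_1)$. Hence $X$ is isotropic over $E(X_1)$, and so over $E$.
\end{proof}

\subsection{Isotropic points}

Recall from \cite[Section 5.2]{Vi} the points $\mathfrak a_{p,E}$ of the Balmer spectrum of $DM(k)^c$, and the order $\stackrel p\geq$ on extensions of $k$. For a smooth projective connected $X$, it is shown there that $M(X)\notin\mathfrak a_{p,E}$ exactly when $X_E$ is isotropic. By definition, the latter condition means that $E/k\stackrel p\geq k(X)/k$. So Theorem \ref{thm-split} gives:

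\begin{corollary}\label{cor-points}
Let $k$ have characteristic zero, and let $\alpha\in H^n(k,\mathbb Q_p/\mathbb Z_p(n-1))$. There is a smooth projective variety $X$ such that, for every $E/k$, the following conditions are equivalent:
\begin{itemize}
\item[(1)] $\alpha_E=0$;
\item[(2)] the point $\mathfrak a_{p,E}$ lies in the support of $M(X)$;
\item[(3)] $E/k\stackrel p\geq k(X)/k$.
\end{itemize}
In particular, there is a least $p$-equivalence class of splitting fields of $\alpha$, and it contains a finitely generated extension.
\end{corollary}

Finally, vanishing of a sum of symbols is a first-order condition on $p$-special fields.

\begin{corollary}
Let $E_i$ be $p$-special fields of characteristic different from $p$, and let $E$ be their ultraproduct. Then $K_n^M(E)/p$ injects into the ultraproduct of the groups $K_n^M(E_i)/p$.
\end{corollary}

\begin{proof}
Suppose that a class written in terms of $m\geq2$ elements vanishes over almost all $E_i$. By Theorem \ref{thm-main}, over each of these fields its vanishing follows from linear and quadratic relations among these elements and at most $m^b$ others. There are finitely many such systems of relations, so one of them has a solution over almost all $E_i$. Each relation says that a given element is a $p$-th power, or that a given algebra of bounded degree is split. These are first-order conditions, so the system has a solution over $E$.
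\end{proof}

\end{document}
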